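\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts,mathrsfs}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\M}{\mathrm{M}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}

\title[Hodge-Riemann relations and correlation bounds]{Hodge-Riemann relations and correlation bounds for Potts model partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the multivariate Tutte polynomial $\Z$ of any matroid satisfies
$\Z\,\partial_i\partial_j\Z\le \frac{3+2\sqrt2}{4}\,\partial_i\Z\,\partial_j\Z$
on the positive orthant when $0<q\le 1$. The signature of its Hessian gives only the constant $2$. For graphs and binary matroids we obtain a constant below $6/5$. In general the constant cannot be less than $4/3$, which disproves a conjecture of Br\"and\'en and Huh, and $4/3$ is the exact constant when one of the two elements is free.
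\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Distinct edges of a random spanning tree are negatively correlated. It is an old question how much of this persists for random forests, for the random-cluster model with $q<1$, and for random bases of a matroid \cite{SW,Kahn,Pem,GW}. The best general answer has come from Hodge theory. Br\"and\'en and Huh showed that, for $0<q\le 1$, the Hessian of the homogeneous multivariate Tutte polynomial of a matroid has a single positive eigenvalue throughout the positive orthant \cite{BH18}. This limits the correlation of two elements to a factor of $2$. Their theorem has since become part of the theory of Lorentzian polynomials \cite{BH20}, and has been extended to morphisms of matroids \cite{EH} and to $\mathrm{M}^\natural$-concave functions \cite{ACD}, but the factor $2$ has remained. In this paper we lower it, by applying the Hodge-Riemann relations to a matroid coupled with its own dual.

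Let $P$ be a polynomial with nonnegative coefficients that has degree at most one in each of the variables $w_i$ and $w_j$. Throughout the paper we write
\[
P=a+b_iw_i+b_jw_j+c\,w_iw_j,
\]
where $a,b_i,b_j,c$ depend on the other variables. For $C\ge 1$, we say that $P$ is \emph{$C$-Rayleigh at $(i,j)$} if
\[
P\,\partial_i\partial_jP\le C\,\partial_iP\,\partial_jP \quad\text{on the nonnegative orthant.}
\]
Since $P\,\partial_i\partial_jP-\partial_iP\,\partial_jP=ac-b_ib_j$ and $\partial_iP\,\partial_jP\ge b_ib_j$, this is equivalent to
\[
ac\le C\,b_ib_j \quad\text{for all positive values of the other variables.}
\]
The following statements have been conjectured. The first is the negative correlation conjecture for the random-cluster model \cite{Kahn,Pem,GW}, the second is due to Huh, Schr\"oter and Wang \cite{HSW}, and the third to Br\"and\'en and Huh \cite{BH20}.

\begin{conjecture*}
At every pair of distinct elements,
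\begin{enumerate}[(1)]\itemsep 5pt
\item\label{ConjGraph} the multivariate Tutte polynomial of a graph is $1$-Rayleigh for $0<q\le 1$,
\item\label{ConjBinary} the basis generating polynomial of a binary matroid is $\frac87$-Rayleigh,
\item\label{ConjAll} the basis generating polynomial of any matroid is $\frac87$-Rayleigh.
\end{enumerate}
\end{conjecture*}

Conjectures (\ref{ConjBinary}) and (\ref{ConjAll}) are known to hold with $2$ in place of $\frac87$, and there are examples attaining $\frac87$ over every field \cite{HSW}. For Conjecture (\ref{ConjGraph}), the best constant we know of that is valid for all graphs with $n$ edges is
\[
\min\Big\{2-\frac2n,\ \frac{(1+q)^2}{4q}\Big\},
\]
due to Tang and Zhang \cite{TZ}. See \cite{CR,Gupta} and the references in \cite{TZ} for results on special graphs.

We prove Conjectures (\ref{ConjGraph}) and (\ref{ConjBinary}) with the constant $1.1964\ldots$ in place of $1$ and $\frac87=1.1428\ldots$. We disprove Conjecture (\ref{ConjAll}), and show that the best constant for all matroids lies between $\frac43$ and $1.4571\ldots$. See Corollaries \ref{Graphs} and \ref{Fields}. We do not determine the best constant, except for pairs in which one element is freer than the other.

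\section{The entries of the Hessian of the multivariate Tutte polynomial}

Let $\M$ be a matroid on $[n]$ with rank function $\rk$, where $n\ge 2$. We write $w^A=\prod_{e\in A}w_e$. The \emph{homogeneous multivariate Tutte polynomial} and the \emph{basis generating polynomial} of $\M$ are
\[
\Z_\M=\sum_{A\subseteq[n]}q^{-\rk(A)}\,w^A\,w_0^{n-|A|}
\qquad\text{and}\qquad
f_\M=\sum_{B\text{ a basis}}w^B .
\]
Fix distinct $i,j\in[n]$, and set $E=[n]\setminus\{i,j\}$. By Euler's formula, the Gram determinant of the vectors $w,e_i,e_j$ with respect to the Hessian of $\Z_\M$ at $w$ is
\[
(n-1)\,\partial_i\partial_j\Z_\M\,\Big(2(n-1)\,\partial_i\Z_\M\,\partial_j\Z_\M-n\,\Z_\M\,\partial_i\partial_j\Z_\M\Big).
\]
By \cite[Theorem 1]{BH18} this determinant is nonnegative, so $\Z_\M$ is $(2-\frac2n)$-Rayleigh at $(i,j)$. The signature of the Hessian can give no more, because the polynomial
$(2-\frac2n)w_0^n+w_0^{n-1}(w_i+w_j)+w_0^{n-2}w_iw_j$ is Lorentzian \cite{BH20}. Our main result shows that, for matroids, the Hodge-Riemann relation on the span of $w,e_i,e_j$ holds with a uniform margin.

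We say that $j$ is \emph{freer} than $i$ if $\rk(A\cup i)\le\rk(A\cup j)$ for all $A\subseteq E$. This is so, for example, when $j$ is a free element of $\M$.

\begin{theorem}\label{Main}
For $0<q\le1$, the polynomial $\Z_\M$ is $C$-Rayleigh at $(i,j)$ with
\begin{enumerate}[(i)]\itemsep 5pt
\item\label{PartAll} $C=\frac{3+2\sqrt2}{4}=1.4571\ldots$ for every $\M$,
\item\label{PartField} $C=\big(1-(3-2\sqrt2)(1-\frac1Q)\big)^{-2}$ if $\M$ is representable over the finite field $\F_Q$,
\item\label{PartFree} $C=\frac43$ if one of $i$ and $j$ is freer than the other,
\item\label{PartQ} $C=(2\sqrt q-q)^{-1}$ for every $\M$.
\end{enumerate}
Among constants independent of $\M$ and $q$, the one in (\ref{PartFree}) is optimal, and those in (\ref{PartAll}) and (\ref{PartField}) cannot be lowered below $\frac43$ and $\frac{4Q}{3Q+1}$ respectively.
\end{theorem}

For $Q=2$, the constant in (\ref{PartField}) is $\frac{36+16\sqrt2}{49}=1.1964\ldots<\frac65$. Since
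\[
(1+q)^2(2\sqrt q-q)-4q=\sqrt q\,(1-\sqrt q)^3(2+\sqrt q+q),
\]
parts (\ref{PartAll}) and (\ref{PartQ}) together are strictly stronger than the constant of \cite{TZ} for all $0<q<1$ and $n\ge4$.

The factor $2$ can also be lowered in the generality of \cite{ACD}. We refer to \cite{Murota} for valuated matroids and $\mathrm{M}^\natural$-concave functions, and to \cite{Oxley} for matroids.

\begin{theorem}\label{Valuated}
For any $\mathrm{M}^\natural$-concave function $\nu:2^{[n]}\to\R\cup\{-\infty\}$, the polynomial $\sum_{A}e^{\nu(A)}w^A$ is $C$-Rayleigh at $(i,j)$ with $C=16/\pi^2=1.6211\ldots$.
\end{theorem}

This covers the polynomials of \cite[Theorem 2]{BH18}, in which the term of $\Z_\M$ indexed by $A$ is weighted by a log-concave function of $|A|$.

Behind Theorem \ref{Main} is a finer inequality for bases. For $S\subseteq\{i,j\}$, let $\B_S$ be the collection of sets $A\subseteq E$ such that $A\cup S$ is a basis of $\M$. The coefficients $a,b_i,b_j,c$ of $f_\M$ are the sums of $w^A$ over $\B_\varnothing,\B_i,\B_j,\B_{ij}$. We introduce a fifth quantity
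\[
m=\sum_{A\in\B_i\cap\B_j}w^A,
\]
which enumerates the common bases of two minors of $\M$. Call a number $\theta$ \emph{admissible} for $\M$ if either $\theta=1$, or $\theta=1-\frac1Q$ and $\M$ is representable over $\F_Q$.

\begin{theorem}\label{Overlap}
Let $\theta$ be admissible for $\M$. For all $w\in\R^E_{>0}$ and all $x,y\in[0,1]$ with $x+y\ge1$, we have
\[
(b_i-m)\,x^2+(b_j-m)\,y^2+m\ \ge\ \big(2xy-\theta(x+y-1)^2\big)\sqrt{ac}.
\]
\end{theorem}

Equality holds, for instance, for the Fano matroid with unit weights, $\theta=\frac12$ and $x=y=1$.

We use Lorentzian polynomials only through the following facts from \cite{BH20}. The zero polynomial counts as Lorentzian.
\begin{enumerate}[(L1)]\itemsep 5pt
\item If $\nu$ is a valuated matroid, then $\sum_Be^{\nu(B)}w^B$ is Lorentzian. In particular, $f_\M$ is Lorentzian \cite[Theorems 3.10 and 3.14]{BH20}.
\item The class of Lorentzian polynomials is closed under limits, products, partial derivatives, and linear substitutions with nonnegative coefficients \cite[Theorem 2.10, Corollaries 2.11 and 2.32]{BH20}.
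\item If $\alpha s^2+\beta st+\gamma t^2$ is Lorentzian, then $\beta^2\ge4\alpha\gamma$.
\end{enumerate}

The first lemma is a known device. Pairing one matroid with the dual of another goes back to the work of Anari, Oveis Gharan and Vinzant on common bases \cite{AOV}, and versions of the lemma underlie \cite{ACD,CCLW,Schweitzer}. We will apply it to two copies of the same matroid, after adding points to the line through $i$ and $j$.

\begin{lemma}\label{Coupling}
Suppose that $F=\sum_{A\subseteq E}F_A(s)\,w^A$ and $G=\sum_{A\subseteq E}G_A(t)\,w^{E\setminus A}$ are Lorentzian in the variables $(w,s)$ and $(w,t)$. Then, for any fixed $w\in\R^E_{>0}$, the polynomial $\sum_{A\subseteq E}w^AF_A(s)\,G_A(t)$ is Lorentzian in $(s,t)$.
\end{lemma}

\begin{proof}
Take new variables $u=(u_e)_{e\in E}$. The polynomial in question is the coefficient of $u^E$ in $F\big((w_eu_e)_{e\in E},s\big)\,G(u,t)$. It is obtained from this product by differentiating once in each $u_e$ and setting $u=0$, so (L2) applies.
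\end{proof}

For $\theta,x,y$ as in Theorem \ref{Overlap}, we set
\[
D=2xy-\theta(x+y-1)^2
\qquad\text{and}\qquad
\xi(A)=\begin{cases}x&\text{if }A\in\B_i\setminus\B_j,\\ y&\text{if }A\in\B_j\setminus\B_i,\\ 1&\text{if }A\in\B_i\cap\B_j.\end{cases}
\]

\begin{lemma}\label{Line}
If $\{i,j\}$ is independent in $\M$, then the following polynomial is Lorentzian:
\[
F=\sum_{A\in\B_\varnothing}w^A+s\sum_{A\in\B_i\cup\B_j}\xi(A)\,w^A+\frac D2\,s^2\sum_{A\in\B_{ij}}w^A .
\]
\end{lemma}

\begin{proof}
We extend $\M$ by a set $T$ of $N$ points on the line spanned by $i$ and $j$. If $\theta=1$, we take any $N\ge 1$ and add the points freely to the line. If $\theta=1-\frac1Q$, we fix a representation $(v_e)$ over $\F_Q$ and add the $N=Q-1$ vectors $v_i+\lambda v_j$ with $\lambda\ne0$.

Let $A\subseteq E$ and $U\subseteq T\cup\{i,j\}$. Any two elements of $T\cup\{i,j\}$ span the line. Hence $A\cup U$ is never a basis when $|U|\ge3$, and when $|U|=2$ it is a basis exactly if $A\in\B_{ij}$. The number of $\tau\in T$ for which $A\cup\tau$ is a basis is as follows.
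\begin{enumerate}[--]\itemsep 2pt
\item It is $0$ if $A$ lies in neither $\B_i$ nor $\B_j$.
\item It is $N$ if $A$ lies in exactly one of them.
\item If $A$ lies in both, it is $N$ in the free case and $N-1$ in the case of $\F_Q$.
\end{enumerate}
Over $\F_Q$, this follows from $\det(A,v_i+\lambda v_j)=\det(A,v_i)+\lambda\det(A,v_j)$.

Put $z=\theta(x+y-1)$, so that $0\le z\le\min\{x,y\}$. In the basis generating polynomial of the extension, substitute
\[
w_i=(x-z)s,\qquad w_j=(y-z)s,\qquad w_\tau=zs/N\ \ \text{for }\tau\in T.
\]
The result is Lorentzian by (L1) and (L2). The coefficient of $s\,w^A$ is $x$ for $A\in\B_i\setminus\B_j$, and $y$ for $A\in\B_j\setminus\B_i$. For $A\in\B_i\cap\B_j$ it is $x+y-z$ in the free case and $x+y-(1+\frac1N)z$ in the case of $\F_Q$. As $1+\frac1N=\frac1\theta$ in the latter case, both values are $1$. For $A\in\B_{ij}$, the coefficient of $s^2w^A$ is
\[
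(x-z)(y-z)+z(x+y-2z)+\binom N2\frac{z^2}{N^2}=xy-\frac12\Big(1+\frac1N\Big)z^2 .
\]
This equals $D/2$ in the case of $\F_Q$, and tends to $D/2$ as $N\to\infty$ in the free case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Overlap}]
The left-hand side is nonnegative, so we may assume $ac>0$. Then $\{i,j\}$ is independent in both $\M$ and its dual $\M^*$, and $\theta$ is admissible for both. Taking complements in $E$ sends the collections $\B_{ij},\B_j,\B_i,\B_\varnothing$ of $\M$ to the collections $\B_\varnothing,\B_i,\B_j,\B_{ij}$ of $\M^*$, in that order. Thus Lemma \ref{Line} for $\M^*$, with $x$ and $y$ interchanged, shows that
\[
G=\sum_{A\in\B_{ij}}w^{E\setminus A}+t\sum_{A\in\B_i\cup\B_j}\xi(A)\,w^{E\setminus A}+\frac D2\,t^2\sum_{A\in\B_\varnothing}w^{E\setminus A}
\]
is Lorentzian. By Lemma \ref{Coupling} for $F$ and $G$, so is
\[
\frac D2\,c\,s^2+\Big(\sum_{A\in\B_i\cup\B_j}\xi(A)^2\,w^A\Big)st+\frac D2\,a\,t^2 .
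\]
The middle coefficient is $(b_i-m)x^2+(b_j-m)y^2+m$, and the theorem follows from (L3).
\end{proof}

\begin{lemma}\label{Bases}
Parts (\ref{PartAll}), (\ref{PartField}) and (\ref{PartFree}) of Theorem \ref{Main} hold with $f_\M$ in place of $\Z_\M$.
\end{lemma}

\begin{proof}
We may assume $ac>0$. Then $b_i$ and $b_j$ are positive, by basis exchange. Apply Theorem \ref{Overlap} with
\[
x=\sqrt{\frac{b_j}{b_i+b_j}}\qquad\text{and}\qquad y=\sqrt{\frac{b_i}{b_i+b_j}} .
\]
Since $x^2+y^2=1$, the terms involving $m$ cancel, and the left-hand side becomes $2xy\sqrt{b_ib_j}$. Dividing by $2xy=(x+y)^2-1$ and using $x+y\le\sqrt2$, we get
\[
\sqrt{b_ib_j}\ \ge\ \Big(1-\theta\,\frac{x+y-1}{x+y+1}\Big)\sqrt{ac}\ \ge\ \big(1-(3-2\sqrt2)\,\theta\big)\sqrt{ac}.
\]
This proves (\ref{PartField}). It also proves (\ref{PartAll}), because $(2\sqrt2-2)^{-2}=\frac{3+2\sqrt2}4$.

For (\ref{PartFree}), suppose that $j$ is freer than $i$. Then $\B_i\subseteq\B_j$, so $m=b_i\le b_j$. Write $g=\sqrt{ac}$, and apply Theorem \ref{Overlap} with $\theta=1$, $x=1$ and $y=g/(g+b_j-b_i)$. This gives
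\[
b_i\ \ge\ 2gy-(g+b_j-b_i)\,y^2=\frac{g^2}{g+b_j-b_i},
\]
and therefore $b_ib_j\ge g^2-gb_i+b_i^2\ge\frac34g^2$.
\end{proof}

The next lemma passes from bases to the Potts model without leaving the class of matroids under consideration.

\begin{lemma}\label{Transfer}
Consider the triples $(\M,i,j)$ satisfying the hypothesis of one of (\ref{PartAll}), (\ref{PartField}), (\ref{PartFree}). If $f_\M$ is $C$-Rayleigh at $(i,j)$ for all these triples, then so are the generating polynomial of the independent sets of $\M$, the generating polynomial of the spanning sets of $\M$, and $\Z_\M$ for $0<q\le1$.
\end{lemma}

\begin{proof}
The inequality $ac\le Cb_ib_j$ survives scaling the polynomial or its variables, fixing some of the other variables, and taking limits.

For $R\ge n$, we define a rank $R$ matroid $\M_R$ on $[n]\sqcup T$. In cases (\ref{PartAll}) and (\ref{PartFree}), let $|T|=2R$, and give $A\cup U$ the rank $\min\{\rk(A)+|U|,R\}$ for $A\subseteq[n]$ and $U\subseteq T$. In case (\ref{PartField}), represent $\M$ in $\F_Q^R$, and let $T$ consist of all vectors of $\F_Q^R$. The triples $(\M_R,i,j)$ and $(\M^*,i,j)$ satisfy the same hypothesis as $(\M,i,j)$. Here we use that $i$ is freer than $j$ in $\M^*$ when $j$ is freer than $i$ in $\M$.

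\emph{Independent sets.} Setting the variables indexed by $T$ equal to $1$ turns $f_{\M_R}$ into $\sum_I\beta_{|I|}w^I$, where $I$ runs over the independent sets of $\M$ and
\[
\beta_k=\binom{2R}{R-k}\qquad\text{or}\qquad\beta_k=\frac1{(R-k)!}\prod_{l=k}^{R-1}(Q^R-Q^l),
\]
according to the construction used. With $\lambda=1$ or $\lambda=Q^R/R$ respectively, $\lambda\beta_{k+1}/\beta_k$ tends to $1$ as $R\to\infty$. Hence $\beta_0^{-1}\sum_I\beta_{|I|}(\lambda w)^I$ tends to $\sum_Iw^I$.

\emph{Spanning sets.} These are the complements of the independent sets of $\M^*$. Up to inverting the variables and multiplying by $w^E$, complementation exchanges $a$ with $c$ and $b_i$ with $b_j$. So this case follows from the previous one.

\emph{The Potts model.} By homogeneity we may set $w_0=1$. For $q=1$ we have $ac=b_ib_j$, so let $q<1$. Setting the variables indexed by $T$ equal to $u>0$ turns the spanning set polynomial of $\M_R$ into $\sum_{A\subseteq[n]}\sigma_{\rk(A)}w^A$, for certain numbers $\sigma_d$. It suffices to choose $u$ so that, after a normalization independent of $d$, the number $\sigma_d$ tends to a fixed positive multiple of $q^{-d}$.

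In the first construction we take $u=q$. Then, by dominated convergence,
\[
\frac{\sigma_d}{\binom{2R}{R}q^R}=\sum_{k\ge0}\frac{\binom{2R}{R-d+k}}{\binom{2R}{R}}\,q^{k-d}\ \longrightarrow\ \frac{q^{-d}}{1-q}.
\]
In the second we take $u=\exp(qR/Q^R)-1$. Counting surjections shows that, for $U\subseteq T$,
\[
u^{|U|}=\sum_{N\ge0}\frac{(qR)^N}{N!}\,\Pr\big(\{v_1,\ldots,v_N\}=U\big),
\]
where $v_1,v_2,\ldots$ are independent uniformly random vectors of $\F_Q^R$. The probability that $h+k$ such vectors span a given quotient of dimension $h$ is $\prod_{l=k+1}^{k+h}(1-Q^{-l})$. Therefore
\[
\frac{R!\,\sigma_d}{(qR)^R}=\sum_{k\ge0}q^{k-d}\,\frac{R^{k-d}\,R!}{(R+k-d)!}\prod_{l=k+1}^{k+R-d}(1-Q^{-l})\ \longrightarrow\ q^{-d}\sum_{k\ge0}q^k\prod_{l>k}(1-Q^{-l}),
\]
since the fraction in the sum is at most $1$ and tends to $1$.
\end{proof}

Our examples are modeled on the spikes of \cite{HSW}, with two legs of large rank in place of several legs of rank two.

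\begin{lemma}\label{Examples}
Over any infinite field, there are representable matroids with $j$ free for which the ratio $ac/b_ib_j$ of $f_\M$ is arbitrarily close to $\frac43$. Over $\F_Q$, there are representable matroids for which it is arbitrarily close to $\frac{4Q}{3Q+1}$.
\end{lemma}

\begin{proof}
Let $V=V_1+V_2$, where $V_1$ and $V_2$ have dimension $d+1$ and meet in a line. Let $v_i$ span this line, and let $v_j\in V$ lie outside $V_1\cup V_2$. Let $E=E_1\sqcup E_2$, where $E_l$ indexes a family of vectors in $V_l$. The \emph{type} of $A\subseteq E$ is $(|A\cap E_1|,|A\cap E_2|)$. For dimension reasons, only the following types occur:
\[
\begin{array}{ll}
\B_\varnothing: & (d+1,d),\ (d,d+1),\\[2pt]
\B_i: & (d,d),\\[2pt]
\B_j: & (d+1,d-1),\ (d,d),\ (d-1,d+1),\\[2pt]
\B_{ij}: & (d,d-1),\ (d-1,d).
\end{array}
\]

Over an infinite field, let $E_l$ consist of $2d$ general vectors of $V_l$, and let $v_j$ be general. Then $j$ is free, and every set of a listed type belongs to the corresponding collection. Put $\beta=\binom{2d}{d\pm1}/\binom{2d}{d}=\frac d{d+1}$. With unit weights, $(a,b_i,b_j,c)$ is proportional to $(2\beta,1,1+2\beta^2,2\beta)$. Thus
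\[
\frac{ac}{b_ib_j}=\frac{4d^2}{3d^2+2d+1}\ \longrightarrow\ \frac43 .
\]

Over $\F_Q$, let $E_l$ consist of all vectors of $V_l$, each with weight $d/Q^{d+1}$. The sets of type $(k_1,k_2)$ in $\B_S$ have total weight $p\,d^{k_1+k_2}/(k_1!\,k_2!)$. Here $p$ is the probability that $k_1$ random vectors of $V_1$ and $k_2$ random vectors of $V_2$, together with the vectors indexed by $S$, form a basis of $V$. As $d\to\infty$, the factor $d^{k_1+k_2}/(k_1!\,k_2!)$ is asymptotic to $d^{2d}/d!^2$ for all listed types. So we only need the limits of the probabilities.

Write $v_j=u_1+u_2$ with $u_l\in V_l$, and note that $v_i$ and $u_l$ are linearly independent. Let $\eta=\prod_{l\ge1}(1-Q^{-l})$. Leave aside for now the type $(d,d)$ in $\B_j$. In every other case, the condition is that the vectors chosen from each $V_l$ give a basis of whichever of $V_l$, $V_l/\langle v_i\rangle$ and $V_l/\langle v_i,u_l\rangle$ has the right dimension. Hence $p$ tends to $\eta^2$.

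In the remaining case, the vectors chosen from $V_l$ must span a hyperplane of $V_l$, which happens with probability tending to $\eta/(1-Q^{-1})$. The hyperplane is then the kernel of a uniformly random nonzero functional $\ell_l$. Since $V$ is the quotient of $V_1\oplus V_2$ by $(v_i,-v_i)$, we have a basis exactly when
\[
\det\begin{pmatrix}\ell_1(v_i)&-\ell_2(v_i)\\ \ell_1(u_1)&\ell_2(u_2)\end{pmatrix}\ne0 .
\]
The matrix is asymptotically uniform, so this has probability tending to $(1-Q^{-1})(1-Q^{-2})$. Hence $p$ tends to $\eta^2(1+Q^{-1})$, and $ac/b_ib_j$ tends to $4/(3+Q^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Parts (\ref{PartAll}), (\ref{PartField}) and (\ref{PartFree}) follow from Lemmas \ref{Bases} and \ref{Transfer}. The last assertion follows from Lemma \ref{Examples}, since for $\M$ of rank $r$ and $w_0=1$ we have
\[
f_\M(w)=\lim_{\epsilon\to0}\,\lim_{q\to0}\,(q/\epsilon)^r\,\Z_\M(\epsilon w_1,\ldots,\epsilon w_n).
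\]

For (\ref{PartQ}), we start as in \cite{TZ}. Choose a random $A\subseteq E$ with probability proportional to $q^{-\rk(A)}w^A$, and consider the $\{q,1\}$-valued random variables
\[
X=q^{1+\rk(A)-\rk(A\cup i)}\qquad\text{and}\qquad Y=q^{1+\rk(A)-\rk(A\cup j)}.
\]
Set $w_0=1$, scale $w_i$ and $w_j$ by $q$, and normalize $\Z_\M$ so that $a=1$. Then
\[
b_i=\mathbb{E}X,\qquad b_j=\mathbb{E}Y,\qquad c=\mathbb{E}\,q^{2+\rk(A)-\rk(A\cup\{i,j\})}\le\mathbb{E}XY,
\]
the inequality being submodularity. Let $\mu=\mathbb{E}\min\{X,Y\}$ and $h=\mathbb{E}\max\{X,Y\}$. The numbers $b_i$ and $b_j$ lie in $[\mu,h]$ and have sum $\mu+h$, so $b_ib_j\ge\mu h$. Also $\mu\ge qh$, and the identity $XY=\min\{X,Y\}+q\max\{X,Y\}-q$ gives
\[
\mu+qh\ \ge\ c+q\ \ge\ 2\sqrt{qc}.
\]

Now add $N$ elements freely to the flat spanned by $i$ and $j$, give each of them weight $qt/N$, and set $w_i=w_j=0$. With the same normalization, the multivariate Tutte polynomial of the extension becomes
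\[
1+ht+\tfrac12\big(1-\tfrac1N\big)c\,t^2+O(t^3).
\]
This function is log-concave for $t\ge0$, by \cite[Theorem 1]{BH18} and the remark following it. Letting $N\to\infty$, we find $h\ge\sqrt c$.

If $h\ge\sqrt{c/q}$, then $\mu h\ge qh^2\ge c$. Otherwise $h$ lies in the interval $[\sqrt c,\sqrt{c/q}]$, on which $h(2\sqrt{qc}-qh)$ is increasing, and so
\[
\mu h\ \ge\ h\,(2\sqrt{qc}-qh)\ \ge\ (2\sqrt q-q)\,c .
\]
In both cases $b_ib_j\ge(2\sqrt q-q)\,ac$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Valuated}]
We use two instances of the transformation of $\mathrm{M}$-concave functions by networks \cite[Sections 6.1 and 9.6]{Murota}.
\begin{enumerate}[(V1)]\itemsep 5pt
\item If $\nu$ is $\mathrm{M}^\natural$-concave on $2^{[n]}$, $R\ge n$ and $|T|=2R$, then $B\mapsto\nu(B\cap[n])$ is a valuated matroid on the $R$-element subsets of $[n]\sqcup T$.
\item Let $\nu$ be a valuated matroid on $[n]$, and let $\omega:T\times\{i,j\}\to\R$ be any function. For $A\subseteq E$ and $U\subseteq T$, take the maximum of $\nu(A\cup\psi(U))+\sum_{\tau\in U}\omega(\tau,\psi(\tau))$ over the injections $\psi:U\to\{i,j\}$. This defines a valuated matroid on $E\sqcup T$.
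\end{enumerate}
By (V1) and the limit $\binom{2R}{R-k}/\binom{2R}{R}\to1$, we may assume that $\nu$ is a valuated matroid, extended by $-\infty$ to sets of other sizes. We may also assume $ac>0$. For $A\subseteq E$, write
\[
p=e^{\nu/2}\qquad\text{and}\qquad\zeta(A)=\sqrt{p(A\cup i)^2+p(A\cup j)^2}.
\]

Apply (V2) to the valuated matroid $\nu/2$, with $T=\{1,\ldots,N\}$ and
\[
\omega(\tau,i)=\log\cos\phi_\tau,\qquad\omega(\tau,j)=\log\sin\phi_\tau,\qquad\phi_\tau=\frac{(2\tau-1)\pi}{4N}.
\]
In the Lorentzian polynomial given by (L1), substitute $w_\tau=\pi s/2N$ for all $\tau\in T$. The coefficients become Riemann sums. For $u,v\ge0$ we have
\[
\int_0^{\pi/2}\max\{u\cos\phi,\,v\sin\phi\}\,d\phi=\sqrt{u^2+v^2},
\]
and consequently
\[
\frac12\int_0^{\pi/2}\!\!\int_0^{\pi/2}\max\{\sin\phi'\cos\phi,\,\cos\phi'\sin\phi\}\,d\phi\,d\phi'=\frac\pi4 .
\]
Letting $N\to\infty$, we see that
\[
\sum_{A\subseteq E}\Big(p(A)+\zeta(A)\,s+\frac\pi4\,p(A\cup\{i,j\})\,s^2\Big)w^A
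\]
is Lorentzian. The same argument for the dual valuated matroid $B\mapsto\nu([n]\setminus B)$ shows that
\[
\sum_{A\subseteq E}\Big(p(A\cup\{i,j\})+\zeta(A)\,t+\frac\pi4\,p(A)\,t^2\Big)w^{E\setminus A}
\]
is Lorentzian. For each $A$, at most one of $p(A)$, $\zeta(A)$ and $p(A\cup\{i,j\})$ is nonzero. So Lemma \ref{Coupling} produces the Lorentzian polynomial $\frac\pi4cs^2+(b_i+b_j)st+\frac\pi4at^2$, and (L3) gives
\[
b_i+b_j\ \ge\ \frac\pi2\sqrt{ac}.
\]
Adding a linear function to $\nu$ replaces $(a,b_i,b_j,c)$ by $(a,\lambda b_i,\lambda^{-1}b_j,c)$, for any $\lambda>0$. Minimizing over $\lambda$, we get $2\sqrt{b_ib_j}\ge\frac\pi2\sqrt{ac}$.
\end{proof}

We expect that the lower bounds $\frac43$ and $\frac{4Q}{3Q+1}$ in Theorem \ref{Main} are the optimal constants, but we have not been able to prove this. Theorem \ref{Overlap} alone does not suffice. For $\theta=1$, the values $b_i=b_j=2m$ and $\sqrt{ac}=(1+\sqrt2)\,m$ satisfy it for all $x$ and $y$, and they attain the constant in (\ref{PartAll}).

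\section{Consequences}

We first turn to graphs. Let $\Gamma$ be a finite connected graph with positive edge weights $w$. The \emph{random-cluster measure} gives an edge set $A$ probability proportional to $q^{k(A)}w^A$, where $k(A)$ is the number of components of the spanning subgraph with edge set $A$. We also consider the measures proportional to $w^A$ on the forests of $\Gamma$, and on the connected spanning subgraphs of $\Gamma$. For forests with arbitrary weights, the bounds of \cite{TZ} reduce to $2-\frac2n$. For the uniform connected spanning subgraph, they give the factor $\frac{10}9$.

\begin{corollary}\label{Graphs}
Let $i$ and $j$ be distinct edges of $\Gamma$. For the random-cluster measure with $0<q\le1$, for the random forest, and for the random connected spanning subgraph, we have
\[
\Pr(i,j\in A)\ \le\ \frac65\,\Pr(i\in A)\,\Pr(j\in A).
\]
For the uniform connected spanning subgraph, $\frac65$ may be replaced by $\frac{126}{121}$.
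\end{corollary}

\begin{proof}
Graphic matroids are binary, and $k(A)+\rk(A)$ is constant. Hence the three partition functions are $\frac65$-Rayleigh at $(i,j)$, by Lemmas \ref{Bases} and \ref{Transfer} with $Q=2$. Multiplying the Rayleigh inequality for $P$ by $w_iw_j/P^2$ gives the first claim.

For the second we follow \cite[Lemma 2.1]{TZ}. We may assume $ac>b_ib_j$, so that $\rho=ac/b_ib_j$ lies in $(1,\frac65]$. Adding an edge preserves connectedness, so $a\le b_i$ and $a\le b_j$. It follows that $c\ge\rho\,b_j$ and $c\ge\rho\,b_i$. Thus
\[
\frac{\Pr(i,j\in A)}{\Pr(i\in A)\Pr(j\in A)}=1+\frac{ac-b_ib_j}{(b_i+c)(b_j+c)}\ \le\ 1+\frac{\rho-1}{(1+\rho)^2}\ \le\ 1+\frac5{121}.\qedhere
\]
\end{proof}

The \emph{correlation constant} $\alpha_\F$ of a field $\F$ is the supremum of the ratio $ac/b_ib_j$ of $f_\M$, taken over all $\F$-representable matroids $\M$, all pairs $i,j$ with $b_ib_j>0$, and all positive weights. The constant $\alpha_{\mathrm{Mat}}$ is the supremum over all matroids. Huh, Schr\"oter and Wang introduced these numbers, showed that they lie between $\frac87$ and $2$, and asked whether $2$ can be lowered \cite{HSW}.

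\begin{corollary}\label{Fields}
For $\alpha=\alpha_{\mathrm{Mat}}$, and for $\alpha=\alpha_\F$ with $\F$ infinite, we have
\[
\frac43\ \le\ \alpha\ \le\ \frac{3+2\sqrt2}4 .
\]
For the field with $Q$ elements, we have
\[
\frac{4Q}{3Q+1}\ \le\ \alpha_{\F_Q}\ \le\ \Big(1-(3-2\sqrt2)\Big(1-\frac1Q\Big)\Big)^{-2}.
\]
\end{corollary}

\begin{proof}
Combine Lemmas \ref{Bases} and \ref{Examples}.
\end{proof}

In particular, Conjecture (\ref{ConjAll}) fails over every field other than $\F_2$. An explicit counterexample is the first matroid in the proof of Lemma \ref{Examples} with $d=5$. It has $22$ elements and rank $11$, and its ratio is $\frac{50}{43}>\frac87$. Corollary \ref{Fields} also shows that the correlation constant depends on the field:
\[
\frac87\ \le\ \alpha_{\F_2}\ <\ \frac65\ \le\ \alpha_\F\qquad\text{for every field $\F\ne\F_2$.}
\]

\begin{thebibliography}{CCLW26}

\bibitem[AOV21]{AOV} Nima Anari, Shayan Oveis Gharan, and Cynthia Vinzant,
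\emph{Log-concave polynomials, I: entropy and a deterministic approximation algorithm for counting bases of matroids}.
Duke Math. J. {\bf 170} (2021), 3459--3504.

\bibitem[ACD$^+$26]{ACD} Federico Ardila-Mantilla, Sergio Cristancho, Graham Denham, Christopher Eur, June Huh, and Botong Wang,
\emph{Tree metrics and log-concavity for matroids}.
\texttt{arXiv:2601.02547}.

\bibitem[BH18]{BH18} Petter Br\"and\'en and June Huh,
\emph{Hodge-Riemann relations for Potts model partition functions}.
\texttt{arXiv:1811.01696}.

\bibitem[BH20]{BH20} Petter Br\"and\'en and June Huh,
\emph{Lorentzian polynomials}.
Ann. of Math. (2) {\bf 192} (2020), 821--891.

\bibitem[CCLW26]{CCLW} Shiqi Cao, Keyi Chen, Yitian Li, and Yuxin Wu,
\emph{Dowling's polynomial conjecture for independent sets of matroids}.
\texttt{arXiv:2601.03809}.

\bibitem[\c{C}R26]{CR} Recep Altar \c{C}i\c{c}eksiz and Mohan Ravichandran,
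\emph{Negative correlations for forests and the $q<1$ random cluster model}.
\texttt{arXiv:2610.00549}.

\bibitem[EH20]{EH} Christopher Eur and June Huh,
\emph{Logarithmic concavity for morphisms of matroids}.
Adv. Math. {\bf 367} (2020), 107094.

\bibitem[GW04]{GW} Geoffrey Grimmett and Stephan Winkler,
\emph{Negative association in uniform forests and connected graphs}.
Random Structures Algorithms {\bf 24} (2004), 444--460.

\bibitem[Gup26]{Gupta} Anish Gupta,
\emph{Edges of the uniform random forest of $K_n$ are pairwise negatively correlated for every $n$}.
\texttt{arXiv:2609.26134}.

\bibitem[HSW22]{HSW} June Huh, Benjamin Schr\"oter, and Botong Wang,
\emph{Correlation bounds for fields and matroids}.
J. Eur. Math. Soc. {\bf 24} (2022), 1335--1351.

\bibitem[Kah00]{Kahn} Jeff Kahn,
\emph{A normal law for matchings}.
Combinatorica {\bf 20} (2000), 339--391.

\bibitem[Mur03]{Murota} Kazuo Murota,
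\emph{Discrete convex analysis}.
SIAM, Philadelphia, 2003.

\bibitem[Oxl11]{Oxley} James Oxley,
\emph{Matroid theory}.
Second edition. Oxford University Press, Oxford, 2011.

\bibitem[Pem00]{Pem} Robin Pemantle,
\emph{Towards a theory of negative dependence}.
J. Math. Phys. {\bf 41} (2000), 1371--1390.

\bibitem[Sch26]{Schweitzer} Adam Schweitzer,
\emph{A note on the ultra log-concavity of matroid intersection}.
\texttt{arXiv:2608.23262}.

\bibitem[SW75]{SW} Paul Seymour and Dominic Welsh,
\emph{Combinatorial applications of an inequality from statistical mechanics}.
Math. Proc. Cambridge Philos. Soc. {\bf 77} (1975), 485--495.

\bibitem[TZ26]{TZ} Pengfei Tang and Zibo Zhang,
\emph{Pairwise correlation bounds for the random-cluster model with cluster weight at most one}.
\texttt{arXiv:2611.11993}.

\end{thebibliography}
\end{document}
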